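\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Z}{\mathcal Z}
\newcommand{\K}{\mathcal K}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\uu}{\mathfrak u}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\newcommand{\rp}{\mathcal R_{\mathrm{punc}}}
\DeclareMathOperator{\Ped}{Ped}
\DeclareMathOperator{\Ad}{Ad}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{rmk}[theorem]{Remark}

\title{An isomorphism theorem for non-simple nuclear C*-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
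For a $*$-homomorphism $\varphi$ between separable nuclear C*-algebras which is bijective on lower semicontinuous traces and is a $KK$-equivalence on every ideal, we show that $\varphi$ is approximately unitarily equivalent to an isomorphism after tensoring with the Jiang--Su algebra $\Z$ and the compact operators. No assumption is made on the ideal lattice, on projections, or on finiteness. We deduce an abstract characterization of the $\Z$-stable AF algebras and a K-theoretic test for absorbing a strongly self-absorbing algebra. We also obtain an isomorphism theorem for C*-algebras of tilings which need not be repetitive.
\end{abstract}

\section{Introduction}

An aperiodic tiling of $\mathbb R^d$ with finite local complexity determines an \'etale groupoid $\rp$, and with it a nuclear C*-algebra. The ideals of this algebra come from open invariant sets of tilings, and its traces come from invariant measures on such sets. If the tiling is repetitive, for instance if it is generated by a primitive substitution, then the algebra is simple. Otherwise it has proper ideals, and these may carry unbounded traces of their own. Here we study the extent to which K-theory and traces determine a nuclear C*-algebra that is not simple.

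Putnam \cite{Pu00} and Phillips \cite{Ph05} analysed the algebra of a primitive substitution through an AF subalgebra which has the same traces, and Starling \cite{St} did the same for its crossed products by finite symmetry groups. Behind this work lay the question of whether such algebras are classified by their Elliott invariant. In the simple case the question has been answered. The tiling algebras absorb the Jiang--Su algebra $\Z$ \cite{IWZ}, and so fall under the classification of simple nuclear $\Z$-stable algebras satisfying the universal coefficient theorem (UCT), see \cite{GLN,TWW,CGSTW}. Strongly outer amenable actions on unital stably finite algebras of this kind have recently been classified as well \cite{Act}. Schafhauser \cite{Sch24} found a form of the classification theorem which does not need the UCT: two unital simple separable nuclear $\Z$-stable algebras are isomorphic if some unital embedding of one in the other is invertible on $KK$-theory and on traces.

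Much less is known without simplicity. Kirchberg classified the separable nuclear stable $\mathcal O_\infty$-stable algebras by ideal-related $KK$-theory \cite{Ki00,Ga24}, but all traces on these algebras are trivial. In the presence of traces, the results we know of assume an inductive limit decomposition, as in \cite{El76,DG97}, or else severely restrict the ideal structure or the K-theory.

In this paper we prove the analogue of Schafhauser's theorem with no restriction on ideals (Theorem \ref{main}): {\em if a $*$-homomorphism $\varphi:A\to B$ of separable nuclear C*-algebras induces a bijection on lower semicontinuous traces and a $KK$-equivalence on every ideal, then $\varphi\otimes\mathrm{id}$ is approximately unitarily equivalent to an isomorphism $A\otimes\Z\otimes\K\to B\otimes\Z\otimes\K$.} The algebras may have any primitive ideal space, and may have both finite and purely infinite subquotients. One consequence is an answer, for all $\Z$-stable algebras, to Effros's request \cite{Ef82} for an abstract characterization of AF algebras (Corollary \ref{AF}).

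The plan of the proof is Schafhauser's \cite{Sch20,Sch24}: invert $\varphi$ modulo elements of negligible trace, and then remove the error using $KK$-theory. The difficulty is that an element can be negligible relative to one ideal and large relative to a smaller one, so no single quotient of an ultrapower can be used. In Section \ref{traces} we introduce instead a family of ideals, one for each ideal of $B$. In Section \ref{inverse} we invert $\varphi$ modulo all of them at once. Section \ref{kk} concerns $KK$-theory with coefficients in this family, and Section \ref{lifting} contains the existence and uniqueness results. The main theorem is proved in Section \ref{iso} and applied to tilings in Section \ref{tilings}.

\section{Traces and Ideals}\label{traces}

Ideals are closed and two-sided, $\K$ denotes the compact operators, and c.p.c.\ means completely positive and contractive. We fix a unital copy of $C[0,1]$ in $\Z$ on which the trace of $\Z$ is Lebesgue measure \cite{Ro04}.

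A {\em trace} on a C*-algebra $C$ is a lower semicontinuous, additive and homogeneous map $\tau:C_+\to[0,\infty]$ with $\tau(0)=0$ and $\tau(x^*x)=\tau(xx^*)$. The cone of traces is denoted $T(C)$. We write $\|x\|_\tau=\tau(x^*x)^{1/2}$ and $d_\tau(c)=\lim_n\tau(c^{1/n})$. We write $\precsim$ for Cuntz subequivalence and $\Ped(I)$ for the Pedersen ideal of $I$. The following facts are standard, see \cite{Pe,ERS}.
\begin{itemize}
\item[(T1)] Each trace is densely finite on some ideal $I$ and infinite outside $I$. The densely finite traces on $I$ correspond to the positive tracial functionals on $\Ped(I)$.
\item[(T2)] If $s\in C_+$ generates $I$ and $t\in\Ped(I)_+$, there are $c,\delta>0$ with $d_\tau(t)\le c\,\tau((s-\delta)_+)$ for all $\tau$.
\item[(T3)] If $E$ is $\K$, or is unital, simple and nuclear with a unique tracial state, then tensoring with its trace is a bijection $T(C)\to T(C\otimes E)$.
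\item[(T4)] If $C$ is nuclear and $\Z$-stable, and $2d_\tau(x)\le d_\tau(y)$ for all $\tau\in T(C)$, then $x\precsim y$.
\end{itemize}
The last combines almost unperforation \cite{Ro04} with \cite[Proposition 6.2]{ERS} and the fact that quasitraces on exact algebras are traces \cite[Remark 2.29]{BK}.

We make the following assumption until the end of Section \ref{lifting}.

\begin{assumption}\label{standing}
$A\subset B$ are separable, nuclear, stable and $\Z$-stable. Restriction $T(B)\to T(A)$ is bijective, and the inclusion $A\cap I\to I$ is a $KK$-equivalence for every ideal $I$ of $B$.
\end{assumption}

We write $T=T(B)$. The letter $I$ always denotes an ideal of $B$, the letter $S$ denotes either $A$ or $B$, and $S(I)=S\cap I$. The ideal of $B$ generated by $s$ is $I_s$.

\begin{lemma}\label{ideals}
The map $I\mapsto A(I)$ is an isomorphism of ideal lattices, and $A(I)$ generates $I$. Restriction is an order isomorphism from the densely finite traces on $I$ onto those on $A(I)$.
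\end{lemma}
\begin{proof}
The traces with $\tau+\tau=\tau$ are those which vanish on an ideal and are infinite elsewhere. So $I\mapsto A(I)$ is bijective, and it preserves intersections. The ideal generated by $A(I)$ meets $A$ in $A(I)$, and hence equals $I$. By (T2), a trace is therefore densely finite on $I$ exactly when it is so on $A(I)$. Extending traces by $\infty$, we see that restriction is an additive bijection between the two cones. By (T1), $\sigma\le\tau$ in either cone if and only if $\tau=\sigma+\rho$ for some $\rho$ in that cone.
\end{proof}

A {\em target} is an algebra $C=A\otimes E$ or $C=B\otimes E$, where $E$ is a finite tensor product of copies of $\Z$ and of matrix algebras. We identify $s$ with $s\otimes1$, and by (T3) we identify $T(C)$ with $T$. Fix a free ultrafilter $\uu$ on $\mathbb N$. Limits in $n$ and the words ``almost all $n$'' refer to $\uu$. We write $D$ for the norm ultrapower $C_\uu$, or $D_A\subset D_B$ when the two cases must be distinguished, and $\iota$ for the inclusion of constant sequences.

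To {\em enlarge} $D$ is to tensor $C$ with finitely many more copies of $\Z$. Maps are then tensored with $1$, Hilbert modules are extended by scalars, and we keep the same notation. Since $C$ is stable, any separable subset of $D$ annihilates some isometries $r_1,r_2,\dots\in M(C)_\uu$ with orthogonal ranges.

For $s\in B_+$ and $z\in C$, let $\nu_s(z)$ be the infimum of those $\eps>0$ for which there is $y\in C$ with
\[
\|z-y\|\le\eps\qquad\text{and}\qquad d_\tau(y^*y)\le\eps\,\tau(s)\quad\text{for all }\tau\in T.
\]
The function $\nu_s$ is subadditive, bounded by the norm and invariant under adjoints, and multiplication by a contraction does not increase it. Since $\|z-y\|\le\eps$ implies $(|z|-\eps)_+\precsim y^*y$, the condition on $\eps$ is equivalent to
\[
d_\tau((|z|-\eps)_+)\le\eps\,\tau(s)\quad\text{for all }\tau\in T.
\]
So $\nu_s(z)$ does not depend on the target in which it is computed. Also, if $\|z\|_\tau^2\le\eps^3\tau(s)$ for all $\tau$, then $\nu_s(z)\le\eps$.

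\begin{defn}
Define ideals of $D$ by
\[
N(s)=\{(z_n)\mid\lim_n\nu_s(z_n)=0\},\qquad J(I)=\overline{\bigcup_{t\in\Ped(I)_+}N(t)}.
\]
A bounded linear map $z:S\to D$ is {\em null} if $z(S(I))\subset J(I)$ for all $I$. We write $\theta\equiv\theta'$ if $\theta-\theta'$ is null.
\end{defn}

These ideals are compatible with enlargement and with the inclusion $D_A\subset D_B$. By (T2) we have $J(I_s)\subset N(s)$. Let $\Sigma_S$ be the countable set of pairs
\[
(s,s^+)=\big((b-2\delta)_+,\,(b-\delta)_+\big),
\]
where $b$ runs through a countable dense subset of $S_+$ and $\delta>0$ is rational. For each $I$, the elements $s$ with $s^+\in\Ped(I)$ are dense in $S(I)_+$. It follows that
\begin{equation}\label{countable}
z\text{ is null}\iff z(s)\in N(s^+)\text{ for all }(s,s^+)\in\Sigma_S.
\end{equation}

We use Kirchberg's $\eps$-test \cite[Lemma A.1]{Ki06} in the following form. Suppose countably many bounded unknowns in $D$ are subject to countably many conditions, each saying that a $*$-polynomial with coefficients in $D$ vanishes or lies in some $N(s)$. If any finitely many conditions can be met up to an arbitrarily small error in norm, then all can be met exactly. By (\ref{countable}), nullity is a condition of this type.

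\begin{lemma}\label{generate}
Let $y,z\in D_+$. Then $z$ lies in the ideal generated by $y$ if and only if for each $\eps>0$ there are $\delta>0$ and $m$ such that, for almost all $n$,
\[
d_\tau((z_n-\eps)_+)\le m\,d_\tau((y_n-\delta)_+)\quad\text{for all }\tau\in T.
\]
In particular, if $Y\subset D_A$, then the ideal of $D_B$ generated by $Y$ meets $D_A$ in the ideal of $D_A$ generated by $Y$.
\end{lemma}
\begin{proof}
For necessity, approximate $z$ by a sum $\sum_{k\le m}x_k^*(y-\delta)_+x_k$. Conversely, (T4) gives $(z_n-\eps)_+\precsim(y_n-\delta)_+^{\oplus2m}$. Hence $(z_n-2\eps)_+=\sum_{k\le2m}x_{k,n}^*x_{k,n}$ with $x_{k,n}\in\overline{(y_n-\delta)_+C}$. The sequences $x_k$ are bounded, and $x_k=g(y)x_k$ for $g(t)=\min(t/\delta,1)$. For the last statement, reduce to countable $Y$ and then to one positive element.
\end{proof}

Call $j\in\Z_\uu$ {\em small} if it is represented by positive contractions whose supports have trace tending to $0$.

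\begin{lemma}\label{small}
Given countably many null maps $z:S\to D$, there are small elements $j,j'$ with $j'j=j$ such that, for all $z$ and $I$, the set $z(S(I))\otimes1$ lies in the ideal of $(C\otimes\Z)_\uu$ generated by $A(I)\otimes j$.
\end{lemma}
\begin{proof}
For $(s,s^+)\in\Sigma_S$, choose a positive contraction $a$ generating $A(I_{s^+})$. By (T2) and Lemma \ref{ideals}, $z(s)\in N(s)\subset N(t)$ for some $t=(a-\delta)_+$. There are countably many choices of $z$ and $s$, so there is one sequence $\eta_n\to0$ such that in each case $\nu_t(z(s)_n)<\eta_n$ for almost all $n$. Choose positive contractions $j_n,j_n'\in C[0,1]$ supported in $[0,3\eta_n]$, with $j_n=1$ on $[0,\eta_n]$ and $j_n'j_n=j_n$. Then
\[
d_\tau((|z(s)_n|-\eta_n)_+)\le\eta_n\tau(t)\le d_\tau((a\otimes j_n-\delta)_+).
\]
By Lemma \ref{generate}, $z(s)\otimes1$ lies in the ideal generated by $a\otimes j$. The result follows by density.
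\end{proof}

\section{Inverting the Inclusion Modulo Null Maps}\label{inverse}

In this section we find a unitary which, modulo null maps, commutes with $A$ and conjugates $B$ into $A$. We do this first for one trace, then for finitely many, and then for all.

Let $p_I\in B^{**}$ and $q_I\in A^{**}\subset B^{**}$ be the support projections of $I$ and $A(I)$. A densely finite trace $\tau$ on $I$ extends normally to $I^{**}$. It is carried by a summand $\N=\pi_\tau(I)''$ of $B^{**}$, and we let $\M\subset\N$ be the weak closure of the image of $A(I)$. The trace is faithful and semifinite on $\M$ and $\N$. By Assumption \ref{standing}, both algebras are injective and of type II$_\infty$ with separable predual (or zero).

\begin{lemma}\label{centre}
The map $z\mapsto z1_\M$ is an isomorphism from the centre of $\N$ onto the centre of $\M$. If $I'$ is an ideal of $B$ and $x\in A(I)^{**}$, then $p_{I'}x$ and $q_{I'}x$ have the same image in $\N$.
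\end{lemma}
\begin{proof}
By the Radon--Nikodym theorem, the central projections $z$ of $\N$ correspond, through $\sigma=\tau(z\,\cdot)$, to the traces $\sigma\le\tau$ on $I$ with $\sigma\wedge(\tau-\sigma)=0$. The same holds for $\M$ and $A(I)$. Lemma \ref{ideals} thus gives a bijection $z\mapsto z'$ of central projections with $\tau(z\,\cdot)=\tau(z'\,\cdot)$ on $\M$. Then $\tau(z(1_\M-z'))=0=\tau((1-z)z')$, and so $z'=z1_\M$.

In $\N$, the projection $1-p_{I'}$ is the largest $z$ for which $\tau(z\,\cdot)$ vanishes on $I\cap I'$. The projection $1_\M-q_{I'}1_\M$ has the same description using $A(I\cap I')$. Since $A(I\cap I')$ generates $I\cap I'$, the two projections correspond.
\end{proof}

\begin{lemma}\label{vn}
Let $\M\subset\N$ be as above, or its cut-down by a central projection of $\N$. For $1\le i\le r$, let $\tau_i\le\tau$ be a normal trace and let $x_i\in\N$ satisfy $\|x_i\|_{\tau_i}<\infty$. Given $\eps>0$, there are a finite dimensional algebra $F\subset\N$ with $\tau(1_F)<\infty$, a c.p.c.\ map $\sigma:\N\to F$, and a self-adjoint $h\in\N$ with $\|h\|\le\pi$, such that
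\begin{enumerate}
\item $e^{\ii h}Fe^{-\ii h}\subset\M$,
\item $\|\sigma(x_i)-x_i\|_{\tau_i}<\eps$ for all $i$, and
\item $\|[h,x_i]\|_{\tau_i}<\eps$ whenever $x_i\in\M$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\mathfrak Z$ be the centre of $\N$ and $\mathcal R$ the hyperfinite II$_1$ factor. By Connes' theorem \cite{Co76} and Lemma \ref{centre}, $\M\cong\mathfrak Z\,\bar\otimes\,\mathcal R\,\bar\otimes\,B(\ell^2)$. So there are matrix units $(e_{pq})_{p,q\ge1}$ in $\M$ with $\sum e_{pp}=1_\M$ and $e_{11}$ finite, and an integer $k$, such that each $x_i\in\M$ lies within $\eps/2\pi$ of $\mathfrak ZM_k$ in $\|\cdot\|_{\tau_i}$. Here $M_k$ is the span of the $e_{pq}$ with $p,q\le k$.

The projections $1_\M-1_{M_k}$ and $1-1_{M_k}$ are properly infinite with central support $1$, and hence equivalent in $\N$. So $\N$ contains matrix units $(f_{pq})$ with $\sum f_{pp}=1$ and $f_{pq}=e_{pq}$ for $p,q\le k$. Using them, write $\N=\mathfrak Z\,\bar\otimes\,\mathcal R\,\bar\otimes\,B(\ell^2)$ with $e_{11}\N e_{11}=\mathfrak Z\,\bar\otimes\,\mathcal R$.

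Choose a projection $g\in\N$ with $\tau(g)<\infty$ and $\|gx_ig-x_i\|_{\tau_i}<\eps/2$ for all $i$. Then choose $F=\mathfrak Z_0\otimes M_l\otimes M_m$ with $\tau(1_F)<\infty$, where $\mathfrak Z_0\subset\mathfrak Z$ is finite dimensional, $M_l\subset\mathcal R$ is unital and $m\ge k$, such that the $\tau$-preserving expectation $E_F$ moves each $gx_ig$ by less than $\eps/2$ in $\|\cdot\|_\tau$. The map $\sigma(x)=E_F(gxg)$ satisfies Condition 2.

The algebra $e_{11}\M e_{11}$ contains a unital copy of $M_l$, and some unitary $v$ of the finite algebra $e_{11}\N e_{11}$ conjugates our $M_l$ onto it. The partial isometry $w=\sum_{p\le m}e_{p1}vf_{1p}$ commutes with $M_k$ and satisfies $wFw^*\subset\M$. Its initial and final projections are finite, so it extends to a unitary $u\in\N$, which again commutes with $M_k$. Let $h$ be a Borel logarithm of $u$, with $e^{\ii h}=u$. Then $h$ commutes with $\mathfrak ZM_k$, and Conditions 1 and 3 follow.
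\end{proof}

\begin{lemma}\label{local}
For $1\le i\le r$, let $\tau_i$ be a densely finite trace on an ideal $I_i$ and let $b_i\in\Ped(I_i)$. Given $\eps>0$, there are a self-adjoint $h\in B$ with $\|h\|\le\pi$ and a c.p.c.\ map $\theta:B\to A$ such that, for all $i$,
\[
\theta(b_i)\in\Ped(I_i),\qquad\|\theta(b_i)-e^{\ii h}b_ie^{-\ii h}\|_{\tau_i}<\eps,
\]
and $\|[h,b_i]\|_{\tau_i}<\eps$ whenever $b_i\in A$.
\end{lemma}
\begin{proof}
For nonempty $\Lambda\subset\{1,\dots,r\}$ put
\[
I_\Lambda=\bigcap_{i\in\Lambda}I_i,\qquad\tau_\Lambda=\sum_{i\in\Lambda}\tau_i|_{I_\Lambda},\qquad p_\Lambda=\prod_{i\in\Lambda}p_{I_i}\prod_{i\notin\Lambda}(1-p_{I_i}),
\]
and define $q_\Lambda$ from the $q_{I_i}$ in the same way. The $p_\Lambda$ are pairwise orthogonal, as are the $q_\Lambda$. Let $\M_\Lambda\subset\N_\Lambda$ be the pair associated to $\tau_\Lambda$, cut down by $p_\Lambda$. By Lemma \ref{centre}, $\M_\Lambda$ is the image of $q_\Lambda A^{**}$. The trace $\tau_i$ is carried by $\bigoplus_{\Lambda\ni i}\N_\Lambda$. Applying Lemma \ref{centre} to $\tau_i$ gives
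\begin{equation}\label{atoms}
\|p_\Lambda x-q_\Lambda x\|_{\tau_i}=0\qquad\text{for }x\in A(I_i)^{**}.
\end{equation}

Apply Lemma \ref{vn} in $\N_\Lambda$ with a very small tolerance. For each $i\in\Lambda$ we use the trace $\tau_i$ with the image of $b_i$, and also with the image of $q_\Lambda b_i$ if $b_i\in A$. We obtain $F_\Lambda$, $\sigma_\Lambda$ and $h_\Lambda$. Put $F=\bigoplus F_\Lambda$ and $H=\sum h_\Lambda\in B^{**}$, and let $\sigma:B\to F$ be the sum of the maps $B\to\N_\Lambda\to F_\Lambda$. Note that $\sigma(b_i)$ has no component in $F_\Lambda$ unless $i\in\Lambda$.

The surjection $q_\Lambda A^{**}\to\M_\Lambda$ is normal, so it splits. Hence there is a $*$-homomorphism $\rho:F\to A^{**}$ which maps $F_\Lambda$ into $q_\Lambda A^{**}$ and induces $\Ad(e^{\ii h_\Lambda}):F_\Lambda\to\M_\Lambda$. By (\ref{atoms}), the numbers
\[
\|\rho\sigma(b_i)-e^{\ii H}b_ie^{-\ii H}\|_{\tau_i}\qquad\text{and, if }b_i\in A,\qquad\|[H,b_i]\|_{\tau_i}
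\]
are as small as we please.

It remains to leave the biduals. We will use that if $\|x\|_\tau<\infty$ and a bounded net $y_\lambda$ tends to $0$ $*$-strongly, then $\|y_\lambda x\|_\tau$ and $\|xy_\lambda\|_\tau$ tend to $0$. By this and Kaplansky's theorem, $H$ may be replaced by some $h\in B$.

Let $e^c_{pq}$ be matrix units for the simple summands of $F$, and say the summand $c$ lies in $F_{\Lambda(c)}$. Put $y^c_p=\rho(e^c_{1p})$, so that $\rho(x)=\sum x^c_{pq}(y^c_p)^*y^c_q$. The column $(y^c_p)_{c,p}$ is a contraction, and $\|y^c_p\|_{\tau_{\Lambda(c)}}<\infty$. First choose positive contractions $k_c\in\Ped(A(I_{\Lambda(c)}))$ with $k_cy^c_p$ close to $y^c_p$ in $\|\cdot\|_{\tau_{\Lambda(c)}}$. Then choose a contractive column $(a^c_p)$ over $A$ so close $*$-strongly to $(y^c_p)$ that $k_ca^c_p$ is also close to $y^c_p$ in this norm. The map
\[
\theta(b)=\sum_{c,p,q}\sigma(b)^c_{pq}\,(k_ca^c_p)^*(k_ca^c_q)
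\]
is c.p.c. Only summands with $i\in\Lambda(c)$ contribute to $\theta(b_i)$. Thus $\theta(b_i)$ lies in $\Ped(I_i)$ and is close to $\rho\sigma(b_i)$ in $\|\cdot\|_{\tau_i}$.
\end{proof}

To pass to all traces we use convexity. Such arguments are familiar for tracial states, see \cite[Section 1.3]{TC} and the references there.

\begin{proposition}\label{tracial}
For the targets $A\otimes\Z$ and $B\otimes\Z$, there are a self-adjoint $h\in D_B$ and a c.p.c.\ map $\theta:B\to D_A$ such that $\theta\equiv\Ad(e^{\ii h})\circ\iota$ and the map $a\mapsto[h,a]$ is null on $A$.
\end{proposition}
\begin{proof}
Fix $\eps>0$ and finitely many pairs $(s_i,s_i^+)\in\Sigma_A\cup\Sigma_B$. The $i$th {\em errors} of a pair $(h,\theta)$ are $\theta(s_i)-e^{\ii h}s_ie^{-\ii h}$ and, if $s_i\in A$, the commutator $[h,s_i]$. By (\ref{countable}), it is enough to find a self-adjoint $h\in B\otimes\Z$ with $\|h\|\le\pi$ and a c.p.c.\ map $\theta:B\to A\otimes\Z$ whose $i$th errors satisfy $\|z\|_\tau^2\le\eps\,\tau(s_i^+)$ for all $\tau\in T$.

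Put $I_i=I_{s_i^+}$, so that $s_i\in\Ped(I_i)$. Let $K_i$ be the set of densely finite traces on $I_i$ with $\tau(s_i^+)\le1$. By (T1) and (T2), it is compact and convex in the topology of pointwise convergence on $\Ped(I_i)$. Consider pairs $(h,\theta)$ over $B$ and $A$ with $\theta(s_i)\in\Ped(I_i)$ for all $i$. Each defines a nonnegative continuous affine function on $K=\prod K_i$, whose value at $(\tau_i)$ is the sum of $\|z\|^2_{\tau_i}$ over all $i$ and all $i$th errors $z$.

By Lemma \ref{local}, the infimum of these functions is $0$ at each point of $K$. Every probability measure on $K$ has a barycentre, so the Hahn--Banach theorem gives pairs $(h_k,\theta_k)$ and convex weights $\lambda_k$ whose weighted sum of functions is less than $\eps/2$ on all of $K$.

Divide $[0,1]$ into intervals of lengths $\lambda_k$. Let $g_k\in C[0,1]\subset\Z$ be a positive contraction supported in the $k$th interval, with $\sum g_k=1$ outside a set of measure $\eta$. Put
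\[
h=\sum_kh_k\otimes g_k,\qquad\theta=\sum_k\theta_k\otimes g_k.
\]
The errors of this pair are functions on $[0,1]$. Where $g_k=1$ they are the errors of $(h_k,\theta_k)$. Elsewhere their norms $\|\cdot\|_\tau$ are bounded independently of $\eta$ and of $\tau\in K_i$. For small $\eta$ we therefore have $\|z\|_\tau^2\le\eps$ whenever $\tau(s_i^+)\le1$. The required inequality follows by scaling $\tau$.
\end{proof}

From now on we fix these $h$ and $\theta$, and write $\chi=\Ad(e^{\ii h})\circ\iota:B\to D_B$. Since $h$ commutes with $A(I)$ modulo $J(I)$, we have
\begin{equation}\label{path}
\Ad(e^{\ii th})\circ\iota|_A\equiv\iota|_A\qquad(0\le t\le1).
\end{equation}

\section{Ideal-Related $KK$-Theory}\label{kk}

A representation $\pi$ of $S$ on a Hilbert $D$-module $H$ is {\em null} if $\langle\xi,\pi(s)\eta\rangle\in J(I)$ for all $I$, all $s\in S(I)$ and all $\xi,\eta\in H$. Equivalently, $\pi(S(I))H\subset HJ(I)$. Let $KK^0(S,J)$ and $KK^1(S,J)$ be the groups of homotopy classes of even and odd Kasparov $(S,D)$-modules with null representations, where homotopies must be null at each parameter value. As $D$ is not separable, we take the inductive limit over its separable subalgebras. This is Kirchberg's ideal-related $KK$-theory, in the generality of \cite{Ga24}, where the coefficient algebra carries any order-preserving family of ideals.

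\begin{proposition}\label{restriction}
Restriction $KK^*(B,J)\to KK^*(A,J)$ is bijective.
\end{proposition}
\begin{proof}
By Lemma \ref{ideals}, $A$ and $B$ have the same primitive ideal space $X$. Dadarlat and Meyer \cite{DM} proved that an element of $E(X;A,B)$ is invertible if its restriction to each ideal is invertible in $E$-theory. Gabe \cite{Ga22} proved that $E(X;\cdot,\cdot)$ and $KK(X;\cdot,\cdot)$ agree for separable nuclear algebras when the action of $X$ on the first is continuous, as it is here. So the inclusion has an inverse in $KK(X;B,A)$, given by a module on which $I$ has coefficients in $A(I)$ for every $I$. The tensor product of such a module with a null module is null. The Kasparov product with this class is therefore defined, and it inverts restriction.
\end{proof}

A {\em cycle} $(M,\pi,F)$ consists of a Hilbert $D$-module $M$, a representation $\pi$ of $S$, and a self-adjoint unitary $F$, such that $[F,\pi(s)]$ is compact with range in $MJ(I)$ whenever $s\in S(I)$. In the even case $M$ is graded, $\pi$ is even and $F$ is odd. We do not ask that $M$ be countably generated or that $\pi$ be null.

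The vectors $\xi$ with $\pi(S(I))\xi\subset MJ(I)$ for all $I$ form a closed submodule $M^{\rm null}$, invariant under $\pi(S)$ and $F$. It contains the ranges of the commutators, because
\[
\pi(s)[F,\pi(t)]=[F,\pi(st)]-[F,\pi(s)]\pi(t).
\]
The {\em core} $M_0$ is the smallest closed invariant submodule containing these ranges. It is countably generated and lies in $M^{\rm null}$, and the commutators are compact operators on it. The {\em class} of the cycle is the class of its core in $KK^*(S,J)$.

Any countably generated invariant module $M_1$ between $M_0$ and $M^{\rm null}$ gives the same class, through the homotopy $\{f\in C([0,1],M_1)\mid f(0)\in M_0\}$. It follows that classes are additive, are compatible with restriction to $A$ and with enlargement, and do not change when $F$ moves along a norm-continuous path of cycles. If $F$ commutes with $\pi$, the class is zero.

\begin{example}\label{pair}
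Let $\varphi\equiv\psi$ be $*$-homomorphisms $S\to D$. The module $D\oplus D$, with $\varphi\oplus\psi$ and the flip, is an even cycle. Its core has the form $H\oplus H$, and we denote its class by $[\varphi,\psi]$. The usual rotation gives
\[
[\varphi_1,\varphi_2]+[\varphi_2,\varphi_3]=[\varphi_1,\varphi_3].
\]
If $u_t$ is a norm-continuous path of unitaries in $1+D$ with $u_0=1$ and $\Ad(u_t)\circ\psi\equiv\psi$, then $[\Ad(u_1)\circ\psi,\psi]=0$. Indeed, $u_t$ gives a path of operators $F$.
\end{example}

\begin{example}\label{dilation}
Call a c.p.c.\ map $\vartheta:S\to D$ {\em multiplicative modulo $J$} if
\[
\delta_s:=\vartheta(s^*s)-\vartheta(s^*)\vartheta(s)\in J(I)\qquad\text{for all }s\in S(I).
\]
Any c.p.c.\ map $B\to D_A$ with $\vartheta\equiv\chi$ is of this kind. Let $(M,\pi)$ be the Stinespring dilation of the unital extension of $\vartheta$, and let $P$ be the projection onto $D\subset M$. The operator $x=(1-P)\pi(s)P$ satisfies $x^*x=\delta_s$. So $(M,\pi,2P-1)$ is an odd cycle, whose class we denote by $\partial\vartheta$.

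Suppose that $\vartheta|_A\equiv\iota|_A$. Restrict the cycle to $A$ and add the summand $(D,\iota,-1)$. Rotating $PM=D$ onto the new copy of $D$ gives a path of cycles, which ends at one whose operator commutes with the representation. So $\partial\vartheta$ restricts to zero on $A$. If $S=B$, then $\partial\vartheta=0$ by Proposition \ref{restriction}.
\end{example}

The next lemma is a version of the stable uniqueness theorem of Lin \cite{Lin02} and Dadarlat--Eilers \cite{DE} which covers both parities. The use of a quasicentral approximate unit to obtain a compact perturbation follows \cite{GS}.

\begin{lemma}\label{trivial}
Let $(M,\pi,F)$ be a cycle with class zero, let $\mathcal F\subset S$ be finite and let $\eps>0$. Then there are a cycle $(L,\sigma,G)$ and an even unitary $w\in1+\K(M_0\oplus L)$ such that $L$ is countably generated, $\sigma$ is null and commutes with $G$, and
\[
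\big\|[\,w(F\oplus G)w^*,\ \pi(s)\oplus\sigma(s)\,]\big\|<\eps\qquad(s\in\mathcal F).
\]
\end{lemma}
\begin{proof}
Take a homotopy from the core to the zero module, over a separable subalgebra of $D$. We normalize it by adding modules with the zero representation. First make its operator a self-adjoint contraction $f$, and replace $f$ by the self-adjoint unitary
\[
\begin{pmatrix}f&(1-f^2)^{1/2}\\(1-f^2)^{1/2}&-f\end{pmatrix}.
\]
Then apply Kasparov's stabilization theorem to the two eigenmodules of this operator in the odd case, or to the even part of the module in the even case. The homotopy now has the form $(H,\pi_t,F')$ with $H$ and $F'$ fixed. Each $\pi_t$ is null, $\pi_t(s)$ is strictly continuous in $t$, and $[F',\pi_t(s)]$ is a norm-continuous path of compact operators. Also $\pi_1=0$, and $(H,\pi_0,F')$ is the sum of the core and a module with the zero representation.

Below, $\approx$ means equality up to an error much smaller than $\eps$, for $s\in\mathcal F\cup\mathcal F^*$. The constant functions contain an approximate unit of $C([0,1],\K(H))$. Taking convex combinations, we find an even positive contraction $c\in\K(H)$, commuting with $F'$, such that
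\[
[c,\pi_t(s)]\approx0\quad\text{and}\quad(1-c)[F',\pi_t(s)]\approx0\quad\text{for all }t.
\]
After this, choose $0=t_0<\dots<t_n=1$ with $\pi_{t_{k-1}}(s)c\approx\pi_{t_k}(s)c$.

Let $H^{\rm op}$ be $H$, with the opposite grading if there is one. On $H\oplus H^{\rm op}$ let $\Phi=F'\oplus-F'$ and let $X$ be the flip. These are anticommuting self-adjoint unitaries. For $y\in\{c,1-c,1\}$, acting diagonally, put $U(y)=\exp(\frac\pi4yX\Phi)$. Then
\[
U(y)\Phi U(y)^*=\cos(\tfrac\pi2y)\Phi+\sin(\tfrac\pi2y)X,
\]
and $U(c)$ is an even unitary in $1+\K(H\oplus H^{\rm op})$. We make two observations.

(a) The operator $U(c)\Phi U(c)^*$ almost commutes with $\pi_{t_{k-1}}(s)\oplus\pi_{t_k}(s)$. Indeed, the cosine almost kills the commutators with $\Phi$, and the sine almost kills the difference of the two representations.

(b) The null representation $\sigma_t=\Ad(U(1)^*)\circ(\pi_t\oplus\pi_t)$ commutes exactly with $\Phi$, since $U(1)\Phi U(1)^*=X$. Also $U(1-c)$ almost commutes with $\pi_t(s)\oplus\pi_t(s)$, and hence
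\[
U(c)\sigma_t(s)U(c)^*\approx\pi_t(s)\oplus\pi_t(s).
\]

Now consider $H\oplus\bigoplus_{k=1}^n(H^{\rm op}\oplus H)$, with representation and operator
\[
\Pi=\pi_0\oplus\bigoplus_k(\pi_{t_k}\oplus\pi_{t_k}),\qquad\Gamma=F'\oplus\bigoplus_k(-F'\oplus F').
\]
Pair each copy of $H$ with the next copy of $H^{\rm op}$. The last copy of $H$ is left over and carries $\pi_1=0$. By (a), there is an even unitary $w_1\in1+\K$ such that $w_1\Gamma w_1^*$ almost commutes with $\Pi(s)$. By (b), there is an even unitary $w_2\in1+\K$ with $\Pi(s)\approx w_2(\pi_0\oplus\bigoplus_k\sigma_{t_k})(s)w_2^*$. These are direct sums, so the errors do not grow with $n$. Take $w=w_2^*w_1$, and let $L$ consist of all the summands other than the core.
\end{proof}

\section{Existence and Uniqueness}\label{lifting}

To use Lemma \ref{trivial} we must fit the auxiliary module $L$ inside $D$, away from the core.

\begin{defn}
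The {\em room} of a pair $\varphi\equiv\psi$ as in Example \ref{pair}, and the {\em room} of a map $\vartheta$ as in Example \ref{dilation}, are
\[
\{v\in D\mid\varphi(s)v=\psi(s)v\text{ for all }s\}\quad\text{and}\quad\{v\in D\mid\delta_sv=0\text{ for all }s\}.
\]
\end{defn}

In the second case, the room consists of those $v\in D\subset M$ with $\pi(S)v\subset D$. In both cases it is a closed right ideal $R$ of $D$ on which $S$ acts by a $*$-representation, which we write as $s\cdot v$. It is killed by the commutators of the cycle, and hence is orthogonal to the core.

Call an $S$-invariant subset $Y\subset R$ {\em full} if, for every $I$, the ideal of $D$ generated by $Y^*(S(I)\cdot Y)$ contains $A(I)$. It is enough to check this for the countably many ideals $I_s$ with $(s,s^+)\in\Sigma_S$, so a full set has a separable full subset. As $\Z$ is simple, $Y\otimes f$ is full in the enlarged algebra for any nonzero $f\in\Z$. A $*$-homomorphism has room $D$, and we call the homomorphism {\em full} if $D$ is full.

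We need the following separation theorem, see \cite[Theorem 4.2]{KR} and \cite[Theorem 2.5]{Ga22}. Let $S$ be separable and nuclear. Let $\mathcal C$ be a point-norm closed cone of completely positive maps from $S$ to a C*-algebra, which with $\eta$ contains every map $s\mapsto\sum_{k,l}d_k^*\eta(s_k^*ss_l)d_l$. If $\rho$ is completely positive, and $\rho(s)$ lies in the ideal generated by $\{\eta(s)\mid\eta\in\mathcal C\}$ for every $s\in S_+$, then $\rho\in\mathcal C$.

The next lemma does the work done for simple algebras by absorption theorems and by property (SI) of Matui and Sato \cite{MS}.

\begin{lemma}\label{absorb}
Let $R$ be a full room, and let $\sigma$ be a null representation of $S$ on a countably generated Hilbert $D$-module $L$. After enlarging $D$, there is an isometric module map $V$ from $L$ into the room such that $V(\sigma(s)\xi)=s\cdot V(\xi)$. Moreover, the room has a full subset orthogonal to $V(L)$.
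\end{lemma}
\begin{proof}
Write $D'=(C\otimes\Z)_\uu$, and $R'$ for the room in $D'$. Fix a separable full set $Y\subset R$, nonzero orthogonal positive elements $f,f'\in\Z$, and generators $\xi_1,\xi_2,\dots$ of $L$. It suffices to find $v_i\in R'$, orthogonal to $Y\otimes f'$, with
\begin{equation}\label{gram}
v_i^*v_k=\langle\xi_i,\xi_k\rangle,\qquad v_i^*(s\cdot v_k)=\langle\xi_i,\sigma(s)\xi_k\rangle,
\end{equation}
since $\xi_i\mapsto v_i$ then extends to the required map. By the $\eps$-test, we need only satisfy (\ref{gram}) approximately, for $i,k\le n$ and for $s$ in a finite set $\mathcal F$.

Apply Lemma \ref{small} to the null maps $s\mapsto\langle\xi_i,\sigma(s)\xi_k\rangle$ to get a small element $j$. Let $R_j$ be the closed right ideal of $D'$ generated by $R\otimes j$. Let $\mathcal C$ be the closed cone generated by the maps
\[
S\to M_n(D'),\qquad s\mapsto\big(y_i^*(s\cdot y_k)\big)_{i,k},\qquad y_1,\dots,y_n\in R_j.
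\]
Since $R$ is full, the values of these maps at $s\in S_+$ generate an ideal containing $M_n(A(I_s)\otimes j)$. By the choice of $j$, this ideal contains $\rho(s)=(\langle\xi_i,\sigma(s)\xi_k\rangle)_{i,k}$. The separation theorem gives $\rho\in\mathcal C$. Thus $\rho$ is approximated, on any finite set, by the coefficients of $n$ vectors in $R_j^{\oplus m}$ for some $m$.

As $j$ is small, (T4) in $\Z$ gives $x_1,\dots,x_m\in\overline{f\Z}_\uu$ with $x_l^*x_l=j^2$ and $x_l^*x_{l'}=0$ for $l\ne l'$. The maps $(v\otimes j)d\mapsto(v\otimes x_l)d$ combine to an isometric $S$-equivariant embedding of $R_j^{\oplus m}$ in $R'$, with range orthogonal to $Y\otimes f'$. So $\rho$ is approximated by the coefficients of vectors $w_1,\dots,w_n\in R'$ orthogonal to $Y\otimes f'$.

Choose a positive contraction $a\in S$ with $asa$ close to $s$ for $s\in\mathcal F$, and take the $w_i$ to approximate $\rho$ on $\{a^2\}\cup a\mathcal Fa$. By stability, there are $w_i'\in D'$ with
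\[
(w_i')^*w_k'=\langle\xi_i,(1-\sigma(a^2))\xi_k\rangle
\]
which are orthogonal to $Y\otimes f'$ and are annihilated by the images of the maps defining the room. Then $v_i=a\cdot w_i+w_i'$ is as required.
\end{proof}

\begin{lemma}\label{commonroom}
Let $\varphi\equiv\psi$ be $*$-homomorphisms $S\to D$ with $[\varphi,\psi]=0$, and suppose the room of the pair is full. After enlarging $D$, there is a unitary $u\in1+D$ with $\Ad(u)\circ\varphi=\psi$.
\end{lemma}
\begin{proof}
Let $H\oplus H$ be the core. Apply Lemma \ref{trivial} to an increasing sequence of finite sets with dense union and to tolerances tending to $0$, and add up the auxiliary modules. We obtain a null representation $\sigma$ on a countably generated module $L$. The off-diagonal entries of the operators $w(F\oplus G)w^*$ give unitaries $u_k\in1+\K(H\oplus L)$ such that
\[
u_k(\varphi(s)\oplus\sigma(s))u_k^*-\psi(s)\oplus\sigma(s)\longrightarrow0.
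\]
These differences lie in $\K(H\oplus L)$.

Embed $L$ in the room by Lemma \ref{absorb}. The room is orthogonal to $H$, so $H\oplus L$ becomes a right ideal of $D$, on which $\varphi$ acts as $\varphi\oplus\sigma$ and $\psi$ acts as $\psi\oplus\sigma$. The induced embedding $\K(H\oplus L)\to D$ carries the above differences to $u_k\varphi(s)u_k^*-\psi(s)$. Now apply the $\eps$-test.
\end{proof}

Two full maps need not have any room in common. We create some, starting from the familiar idea \cite{DE,Sch20} that one copy of a full map can serve to stabilize another.

\begin{proposition}\label{unique}
Let $\varphi\equiv\psi$ be full $*$-homomorphisms $S\to D$ with $[\varphi,\psi]=0$. After enlarging $D$, there is a unitary $u\in1+D$ with $\Ad(u)\circ\varphi=\psi$.
\end{proposition}
\begin{proof}
The pair $(\varphi\oplus\varphi,\psi\oplus\varphi)$ in $M_2(D)$ has class zero. Its room contains the second summand and so is full. By Lemma \ref{commonroom} we may assume that $\Ad(v)\circ(\varphi\oplus\varphi)=\psi\oplus\varphi$ for a unitary $v\in1+M_2(D)$. Both $\Ad(v)$ and $\Ad(v^*)$ then preserve the $\equiv$-class of $\varphi\oplus\varphi$. With $O_t$ the scalar rotation through the angle $\pi t/2$, the unitaries
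\[
U_t=(v\oplus1)O_t(v^*\oplus1)O_t^*\in1+M_4(D)
\]
run from $1$ to $v\oplus v^*$ and satisfy $\Ad(U_t)\circ\varphi^{\oplus4}\equiv\varphi^{\oplus4}$.

Fix an embedding $C_0((0,1],M_4)\subset\Z$ and enlarge $D$ by this copy of $\Z$. The function $W(t)=U_{\min(2t,1)}$ defines a unitary $W$, and we put $\varphi'=\Ad(W)\circ\varphi$. The path $W(r\,\cdot)$, $0\le r\le1$, shows that $\varphi'\equiv\varphi$ and $[\varphi',\varphi]=0$. Hence $[\varphi',\psi]=0$.

Let $f=g\otimes e_{11}\in\Z$, where $g\neq0$ is supported in $[1/2,1]$. On this interval the first summand of $\varphi'$ is $\psi$. So the room of $(\varphi',\psi)$ contains $y\otimes f$ for every $y$ in the algebra before enlargement, and is full because $\psi$ is. Apply Lemma \ref{commonroom} again.
\end{proof}

We turn to existence. The map $\theta$ of Proposition \ref{tracial} may have no room. It may even be zero when $B$ is purely infinite.

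\begin{lemma}\label{makeroom}
After enlarging, there is a c.p.c.\ map $\vartheta:B\to D_A$ with $\vartheta\equiv\chi$ whose room is full.
\end{lemma}
\begin{proof}
Let $\delta_s$ be the defects of $\theta$. Modulo $J(I)$, the elements of $I$ lie in the multiplicative domain of $\theta$. Hence $\theta(I)\delta_s\subset J(I)$ for all $s\in B$. Applying the $\eps$-test to an approximate unit of $C^*(\delta_s\mid s\in B)$, we find a positive contraction $c\in D_A$ such that $\delta_s(1-c)=0$ for all $s$ and the map $\theta(\cdot)c$ is null. So $(1-c)D_A$ lies in the room of $\theta$, and
\[
z(s)=\chi(s)-(1-c)\theta(s)(1-c)
\]
is a null map $B\to D_B$. Choose $j$ and $j'$ for $z$ by Lemma \ref{small}, and enlarge.

By Kirchberg's theorem \cite{Ki00,Ga20}, every isomorphism between the ideal lattices of two separable, nuclear, stable, $\mathcal O_2$-stable algebras is induced by a $*$-isomorphism. This gives a $*$-homomorphism
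\[
\Psi:B\to B\otimes\mathcal O_2\cong A\otimes\mathcal O_2\subset M(A\otimes\K)\cong M(A)
\]
such that $A\Psi(I)A$ generates $A(I)$ for every $I$. Let $(a_k)$ be an approximate unit of $A$. For fixed $k$ the map $s\mapsto a_k\Psi(s)a_k\otimes j'$ is null, by (T2) and because $j'$ is small. By (\ref{countable}), if $k(n)\to\infty$ slowly enough, then
\[
\kappa(s)=\big(a_{k(n)}\Psi(s)a_{k(n)}\otimes j'_n\big)_n
\]
is a null c.p.c.\ map. It satisfies $\kappa(s)(y\otimes j)=\Psi(s)y\otimes j$ for $y\in A$.

Choose a multiplier isometry $r$ with $\theta(B)r=0$, and put $\vartheta=\theta+r\kappa r^*$. This map is c.p.c.\ and $\vartheta\equiv\chi$. Its room contains $\theta(B)(1-c)D_A$ and $r(A\otimes j)$. So the coefficients of $I$ on the room generate an ideal containing $(1-c)\theta(I)(1-c)$ and $A(I)\otimes j$. The ideal they generate in $D_B$ then contains $z(I)$, hence $\chi(I)$, and hence $A(I)$. By Lemma \ref{generate}, the ideal they generate in $D_A$ also contains $A(I)$.
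\end{proof}

\begin{proposition}\label{exist}
After enlarging, there is a full $*$-homomorphism $\psi:B\to D_A$ such that $\psi\equiv\chi$ and $[\psi|_A,\iota|_A]=0$, the class being computed over $D_A$.
\end{proposition}
\begin{proof}
We work in $D=D_A$. Let $\vartheta$ be as in Lemma \ref{makeroom}, with dilation $(M,\pi,P)$. By (\ref{path}) we have $\vartheta|_A\equiv\iota|_A$, and so $\partial\vartheta=0$ by Example \ref{dilation}. Apply Lemma \ref{trivial} to an increasing sequence of finite sets with dense union and to tolerances tending to $0$. Let $L=L_+\oplus L_-$ be the sum of the auxiliary modules, split according to the eigenvalues of $G$. By Lemma \ref{absorb}, we may embed $L_+$ in the room of $\vartheta$, orthogonally to a separable full set $Y$.

On $M'=M\oplus L_-$ put $\pi'=\pi\oplus\sigma|_{L_-}$ and $P'=P\oplus0$. Then $M_0\oplus L_+\oplus L_-$ is an invariant submodule of $M'$ on which $\pi'$ is null. The unitaries from Lemma \ref{trivial} are compact perturbations of $1$ on this submodule, so they extend to unitaries $w_k$ on $M'$. The commutators $[w_kP'w_k^*,\pi'(s)]$ are compact operators on the same submodule, so they tend to $0$ in norm on $M'$. Hence the c.p.c.\ maps
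\[
\psi_k(s)=P'w_k^*\pi'(s)w_kP'
\]
are asymptotically multiplicative.

For $s\in I$, the operator $w_k^*\pi'(s)w_k-\pi'(s)$ is compact with range in $M'J(I)$. So $\psi_k$ takes values in $D$, and $\psi_k\equiv\vartheta$. Also $w_k$ fixes $Y$ pointwise, so $\psi_k(s)y=\vartheta(s)y$ for $y\in Y$. The $\eps$-test now gives a $*$-homomorphism $\psi_0\equiv\vartheta$ which agrees with $\vartheta$ on $Y$, and is therefore full.

It remains to correct the class. By Proposition \ref{restriction}, $[\iota|_A,\psi_0|_A]$ is the restriction of some $x\in KK^0(B,J)$. Normalizing the operator as in Lemma \ref{trivial}, we represent $x$ by two null representations $\rho,\sigma$ of $B$ on one module $L'$, with compact difference. By Lemma \ref{absorb}, we may regard $L'$ as a right ideal of $D$, orthogonal to a full set, on which $\psi_0$ acts as $\sigma$. Then $\K(L')\subset D$, and
\[
\psi=\psi_0+(\rho-\sigma)
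\]
is a full $*$-homomorphism with $\psi\equiv\psi_0$ and $[\psi,\psi_0]=x$. By additivity, $[\psi|_A,\iota|_A]=0$.
\end{proof}

\section{The Isomorphism Theorem}\label{iso}

We now drop Assumption \ref{standing} and prove the main result.

\begin{theorem}\label{main}
Let $\varphi:A\to B$ be a $*$-homomorphism between separable nuclear C*-algebras. Suppose that
\begin{enumerate}
\item $\tau\mapsto\tau\circ\varphi$ is a bijection $T(B)\to T(A)$, and
\item $\varphi:\varphi^{-1}(I)\to I$ is a $KK$-equivalence for every ideal $I$ of $B$.
\end{enumerate}
Then $\varphi\otimes\mathrm{id}:A\otimes\Z\otimes\K\to B\otimes\Z\otimes\K$ is approximately unitarily equivalent to an isomorphism.
\end{theorem}
\begin{proof}
The trace which is infinite on every nonzero element of $A_+$ factors through $\varphi$, so $\varphi$ is injective. Both conditions survive tensoring with $\Z\otimes\K$, so we may suppose that Assumption \ref{standing} holds.

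Let $\psi$ be given by Proposition \ref{exist}. We enlarge as needed. Proposition \ref{unique}, with $S=A$, gives a unitary $v\in1+D_A$ with $\psi|_A=\Ad(v)\circ\iota|_A$.

Now regard $\psi$ as a map into $D_B$. The class $[\psi,\chi]\in KK^0(B,J)$ restricts on $A$ to
\[
[\psi|_A,\iota|_A]+[\iota|_A,\chi|_A].
\]
The first term is zero by the choice of $\psi$, and the second is zero by (\ref{path}) and Example \ref{pair}. By Proposition \ref{restriction}, $[\psi,\chi]=0$. Both maps are full, so Proposition \ref{unique}, with $S=B$, gives a unitary $v'\in1+D_B$ with $\psi=\Ad(v')\circ\chi$. The unitary $u=v^*v'e^{\ii h}$ lies in $1+(B\otimes\Z^{\otimes k})_\uu$ for some $k$. It commutes with $A$, and $uBu^*\subset(A\otimes\Z^{\otimes k})_\uu$.

Consider the inclusion $A\otimes\Z^{\otimes\infty}\subset B\otimes\Z^{\otimes\infty}$. Given finite subsets of the two algebras, we may assume that they involve only the first $m$ copies of $\Z$. Let unitaries representing $u$ act on $B$ and on the next $k$ copies. They almost commute with the first set, and they conjugate the second set almost into $A\otimes\Z^{\otimes\infty}$. By one-sided intertwining \cite[Proposition 2.3.5]{Ro02}, an inclusion of separable C*-algebras which admits such multiplier unitaries is approximately unitarily equivalent to an isomorphism. Since $\Z^{\otimes\infty}\cong\Z$, this completes the proof.
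\end{proof}

\begin{corollary}\label{uct}
In Theorem \ref{main}, if $A$ and $B$ are $\Z$-stable then they are stably isomorphic, and they are isomorphic if in addition $\varphi$ is unital. If all ideals of $A$ and $B$ satisfy the UCT, then the conclusion of the theorem holds if and only if $\varphi$ is bijective on traces and on the K-theory of every ideal.
\end{corollary}
\begin{proof}
In the unital case, the isomorphism takes $1\otimes1\otimes e_{11}$ to a projection equivalent to $1\otimes1\otimes e_{11}$, and we pass to corners. Under the UCT, an isomorphism on K-theory is a $KK$-equivalence. Conversely, approximately unitarily equivalent maps agree on traces and on the K-theory of ideals.
\end{proof}

\begin{corollary}\label{AF}
A separable $\Z$-stable C*-algebra $A$ is AF if and only if it is nuclear, it has real rank zero and stable rank one, its ideals satisfy the UCT, $K_1(A)=0$, and $K_0(A)$ is unperforated.
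\end{corollary}
\begin{proof}
The conditions are clearly necessary. For the converse we may assume that $A$ is stable. The group $K_0(A)$ has Riesz interpolation \cite{Zh}, so by \cite{EHS} it is order isomorphic to $K_0(F)$ for a stable AF algebra $F$. As $A$ has cancellation, this isomorphism is induced by a $*$-homomorphism $\varphi:F\to A$, which is then an isomorphism on the semigroups of projections.

For nuclear algebras of real rank zero, the ideals are given by the order ideals of this semigroup, and the traces by its homomorphisms to $[0,\infty]$. So $\varphi$ is bijective on traces and on $K_0$ of each ideal. Projections lift from $A/I$ and $K_1(A)=0$, so $K_1(I)=0$ for every ideal $I$. By Corollary \ref{uct}, $A\cong F\otimes\Z$.

Since $\K\otimes\Z$ does not have real rank zero, $F$ has no elementary subquotient. An AF algebra with this property is $\Z$-stable \cite{RT}, and so $A\cong F$.
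\end{proof}

The analogue of the next result for strongly purely infinite algebras is due to Gabe \cite{Ga22}.

\begin{corollary}
Let $A$ be separable, nuclear and $\Z$-stable, and let $\mathcal D$ be a finite strongly self-absorbing C*-algebra. If $I\to I\otimes\mathcal D$ is a $KK$-equivalence for every ideal $I$ of $A$, then $A\cong A\otimes\mathcal D$.
\end{corollary}
\begin{proof}
By (T3), Theorem \ref{main} applies to $A\to A\otimes\mathcal D$. So $A\otimes\K$ is $\mathcal D$-stable, and this property passes to hereditary subalgebras \cite{TW}.
\end{proof}

\section{Tiling Groupoids}\label{tilings}

The groupoid $\rp$ of a space of aperiodic tilings with finite local complexity is amenable, ample and principal, whether or not the tilings are repetitive. Its semidirect product by a finite symmetry group is amenable and ample, but may have isotropy.

Call a second countable, Hausdorff, amenable, ample groupoid {\em almost principal} if its units with trivial isotropy are dense in every closed invariant set, and have full measure for every invariant Radon measure on an open invariant set. Two constructions give an inclusion $C^*_r(\mathcal H)\subset C^*_r(\mathcal G)$ together with a map $p:\mathcal G^{(0)}\to\mathcal H^{(0)}$.
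\begin{itemize}
\item $\mathcal H$ is an open subgroupoid of $\mathcal G$ with the same units, and $p$ is the identity. This is the situation of \cite{Pu00,Ph05,St}.
\item $\mathcal G$ is the transformation groupoid of an action of $\mathcal H$ whose anchor map $p$ is proper and surjective. This occurs when labels are removed from the tiles of a tiling.
\end{itemize}

\begin{corollary}
In either case, suppose that $\mathcal H$ and $\mathcal G$ are almost principal and that $U\mapsto p^{-1}(U)$ is a bijection between their open invariant sets. Suppose also that, for each such $U$,
\begin{enumerate}
\item $p_*$ is a bijection from the $\mathcal G$-invariant Radon measures on $p^{-1}(U)$ to the $\mathcal H$-invariant Radon measures on $U$, and
\item $K_*(C^*_r(\mathcal H|_U))\to K_*(C^*_r(\mathcal G|_{p^{-1}(U)}))$ is an isomorphism.
\end{enumerate}
Then $C^*_r(\mathcal H)\otimes\Z\otimes\K\cong C^*_r(\mathcal G)\otimes\Z\otimes\K$.
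\end{corollary}
\begin{proof}
The ideals of the two nuclear algebras are given by the open invariant sets \cite{Re91}, and they satisfy the UCT \cite{Tu}. Applying \cite{Ne} to the corners given by compact open sets of units, we see that the densely finite traces on these ideals are given by the invariant Radon measures. By (T1), the inclusion is bijective on traces, and Corollary \ref{uct} applies.
\end{proof}

We end with two remarks on the scope of these results.

\begin{rmk}
Theorem \ref{main} takes a $*$-homomorphism as its input. We have not determined when an abstract isomorphism between the ideal-related $KK$-theory and traces of two algebras is induced by a $*$-homomorphism. In Corollary \ref{AF} such a map is available because its domain is AF. Any other existence theorem for model algebras can be combined with Theorem \ref{main} in the same way.
\end{rmk}

\begin{rmk}
The factor $\Z$ cannot be dropped, as the inclusion $\mathbb C\subset\Z$ shows. We have not addressed which non-repetitive tilings have $\Z$-stable algebras.
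\end{rmk}

\end{document}
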